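\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}
\newcommand{\lam}{\lambda}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title[Stability with Arbitrary Heat Release]{On the Stability and Instability
of Viscous Strong Detonation Waves with Arbitrary Heat Release}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lyng and Zumbrun showed that the stability index of an ideal-gas strong
detonation is consistent with stability in the ZND limit, and they proved
spectral stability for small heat release. We prove spectral stability in the
ZND limit with no restriction on heat release or overdrive. For adiabatic index
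$1<\gamma\le2$, it suffices that the Neumann shock be stable and that an
integral of the temperature sensitivity of the reaction rate lie below an
absolute constant. With a recent theorem of Humpherys on strong shocks, this
gives stability of all sufficiently fast detonations, in particular of all
detonations with large heat release, for an explicit range of transport ratios.
Some hypothesis on the kinetics is necessary. We prove that Arrhenius
detonations whose burned state is hotter than the Neumann state are unstable at
large activation energy, and that oscillatory instabilities occur.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Preliminaries}\label{intro}

\subsection{Introduction}
A planar detonation may travel steadily, or it may pulsate, or ``gallop.''
Computations going back to Erpenbeck \cite{Er2} and Lee and Stewart \cite{LS}
point to the sensitivity of the reaction rate to temperature as the deciding
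factor. At zero activation energy the computed waves are stable however much
heat is released (see \cite{Z3}), while at large activation energy they are
unstable. We know of no proof of either statement for the equations of gas
dynamics. In this paper we prove versions of both.

The Evans function analysis of the reacting Navier--Stokes equations was begun
by Lyng and Zumbrun \cite{LZ}. They showed that for an ideal gas, in the ZND
limit of small dissipation, the number of unstable eigenvalues is even. They
also showed that there are none if the heat release $q$ is small and the
underlying shock is stable. Since then Texier and Zumbrun \cite{TZ} have passed
from spectral to nonlinear stability, and Zumbrun \cite{Z1} has reduced
stability in the ZND limit to that of the inviscid detonation and of its viscous
Neumann shock. For the inviscid detonation, stability has been proved in the
limits of small heat release and of high overdrive \cite{Z2}. In both limits the
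heat released is negligible against the internal energy behind the shock. For
heat release of order one, proofs have been confined to Majda's scalar model;
see \cite{RV,JY} for step ignition functions and \cite{JYZ} for more general
ones. Instability at large activation energy is known from numerics and from
formal asymptotics \cite{BL,BN}.

In Lagrangian coordinates the equations studied in \cite{LZ} read
\begin{equation}\label{rns}
\begin{aligned}
\tau_t-u_x&=0,\\
u_t+p_x&=\eps(\nu\tau^{-1}u_x)_x,\\
E_t+(pu)_x&=\eps(\kappa\tau^{-1}T_x+\nu\tau^{-1}uu_x)_x+qr,\\
z_t&=\eps(d\tau^{-2}z_x)_x-r,\qquad r=k\varphi(T)z.
\end{aligned}
\end{equation}
Here $\tau,u,p,T,z$ are specific volume, velocity, pressure, temperature and
mass fraction of reactant, and $E=e+u^2/2$. The constants $\nu,\kappa,d,k,q$ are
positive, and the ZND limit is $\eps\to0$. The gas is ideal and polytropic:
$$p\tau=(\gamma-1)e,\qquad e=c_vT,\qquad\gamma>1.$$
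The ignition function $\varphi$ is smooth and nondecreasing, zero for $T\le T_i$
and positive for $T>T_i$. We measure its sensitivity by
$$\Theta(T)=T\varphi'(T)/\varphi(T)\ge0.$$
We say that the kinetics are Arrhenius, with activation temperature $\E\ge0$, if
$\varphi=e^{-\E/T}$ at all temperatures of the reaction zone. In that case
$\Theta=\E/T$.

\subsection{Plan of the Paper}
The rest of Section~\ref{intro} describes the profiles, quotes the results that
we use, and states our theorems. In Section~\ref{lop} we put the inviscid
stability determinant in a convenient form and evaluate it at low and high
frequency. Section~\ref{stabsec} contains the proof of stability, and
Section~\ref{instabsec} the proof of instability.

\subsection{The ZND Model}
With $\eps=0$, system \eqref{rns} becomes
$$W_t+f(W)_x=R(W),$$
where $W=(\tau,u,E,z)$, $f=(-u,p,pu,0)$ and $R=(0,0,qr,-r)$. A strong ZND
detonation of speed $\sigma>0$ consists of a shock, which takes the unburned
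state $W_+$ to the Neumann state $W_*$, followed by a subsonic reaction zone,
which leads from $W_*$ to the burned state $W_-$. We always assume that
$T_+<T_i$ and that $T>T_i$ on the closure of the reaction zone.

Take $u_+=0$ and put $p_s=(p_++\sigma^2\tau_+)/(\gamma+1)$. The scaling
$$(x,\tau,u,p,e,q)\mapsto
(x/\sigma,\ \sigma^2\tau/p_s,\ \sigma u/p_s,\ p/p_s,\
\sigma^2e/p_s^2,\ \sigma^2q/p_s^2),$$
a variant of the one in \cite{Z2}, makes $\sigma=1$ and $p_++\tau_+=\gamma+1$.
We choose the unit of temperature so that $T=p\tau$. None of this affects
$\Theta$, $\E/T$ or the time scale. Write
$$\beta=\frac{\gamma-1}{\gamma},\qquad b=2-\beta,\qquad s=p-1,\qquad\xi=t-x.$$
The reaction zone is $\xi>0$. Conservation of mass, momentum and energy gives
$$\tau=\gamma+1-p,\qquad u=p-p_+,\qquad E-pu+qz=\text{constant}.$$
Along this line $d(E-pu)/dp=-bs/\beta$. It follows that
\begin{equation}\label{profile}
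\begin{gathered}
0<p_+=2-p_*<1<p_-<p_*<2,\qquad u_*=2s_*<p_*,\\
z=\frac{s^2-s_-^2}{s_*^2-s_-^2},\qquad q=\frac{b}{2\beta}(s_*^2-s_-^2).
\end{gathered}
\end{equation}
Strong detonations are thus parametrized by the pair $(p_-,p_*)$. The limits
$p_-\to p_*$, $p_-\to1$ and $p_*\to2$ are those of small heat release, of the
Chapman--Jouguet wave, and of an infinitely strong Neumann shock.

The pressure decreases monotonically through the reaction zone, and we use it as
the independent variable. From Section~\ref{lop} on, a prime denotes $d/dp$.
With $M$ the Mach number of the flow relative to the wave and $h=-dp/d\xi$, we
have
\begin{equation}\label{coeff}
M^2=\frac{\tau}{\gamma p},\qquad 1-M^2=\frac{bs}{p},\qquad
h=k\varphi(T)\frac{s^2-s_-^2}{2s},\qquad \frac{qr}{h}=\frac{bs}{\beta}.
\end{equation}

\subsection{The Evans Function and the ZND Limit}
The stability determinant of a ZND detonation is due to Erpenbeck \cite{Er1}. We
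use its dual form \cite{JLW,HZ,Z3}. For $\re\lam>0$ the adjoint of the
linearized interior equation,
\begin{equation}\label{adjoint}
\ell_\xi\,(\mathrm{Id}-df)=\ell\,(\lam-dR),\qquad\xi>0,
\end{equation}
has a one-dimensional space of row-vector solutions that decay as
$\xi\to\infty$. This space extends analytically across $\re\lam=0$. If $\ell$
spans it, the \emph{Lopatinski determinant} is, up to a nonvanishing factor,
\begin{equation}\label{D}
D(\lam)=\ell(0)\cdot\big(\lam(W_*-W_+)-R(W_*)\big).
\end{equation}
For a viscous detonation or a viscous shock, the Evans function takes the place
of $D$; see \cite{LZ,Z1}. Its zeros in $\re\lam>0$ are the unstable eigenvalues.

\begin{defn}
A ZND detonation, viscous detonation or viscous shock is \emph{stable} if the
only zero of its determinant in $\re\lam\ge0$ is a simple zero at $\lam=0$.
\end{defn}

We use two results from the literature. In the first, existence is from
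\cite{GS,Wi}, parts (i) and (ii) are from the main theorem of \cite{Z1}, and
part (iii) is from \cite{TZ}.

\begin{thm}\label{limit}
Fix a strong ZND detonation and the constants $\nu,\kappa,d$. For small
$\eps>0$, system \eqref{rns} has a traveling wave $\bar W^\eps$ with the same
speed and end states. As $\eps\to0$ it converges to the ZND profile away from
the shock, and to the viscous Neumann shock on the scale $x/\eps$.
\begin{enumerate}
\item[(i)] If the ZND detonation and the viscous Neumann shock are stable, then
$\bar W^\eps$ is stable for all sufficiently small $\eps$.
\item[(ii)] Each zero of $D$ in $\re\lam>0$ is a limit, as $\eps\to0$, of
eigenvalues of the linearization about $\bar W^\eps$.
\item[(iii)] If $\bar W^\eps$ is stable, then it is nonlinearly asymptotically
orbitally stable under small perturbations in $L^1\cap H^3$.
\end{enumerate}
\end{thm}

The second is part of Corollary~1.2 of the preprint \cite{Hu}, which builds on
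\cite{HLZ}. We need it only for Corollary~\ref{fast}.

\begin{thm}[Humpherys]\label{shock}
Let $1<\gamma<3$, and suppose that
\begin{equation}\label{transport}
\frac23<\frac{\kappa}{c_v\nu}\le\frac95\qquad\text{or}\qquad
\frac{\kappa}{c_v\nu}=\gamma.
\end{equation}
Then every viscous shock of sufficiently large Mach number is stable.
\end{thm}

\subsection{Discussion}
\subsubsection{Stability Conditions}
The stability index of \cite{LZ} compares the signs of the determinant near
$\lam=0$ and near $\lam=+\infty$, so it cannot detect a pair of unstable
eigenvalues. We estimate $D$ on the whole half plane instead. The estimate
involves the kinetics only through the dimensionless number
\begin{equation}\label{K}
K=\int_{\text{reaction zone}}\Theta\,\Big|d\log\frac p\tau\Big|
=\int_{p_-}^{p_*}\Theta\Big(\frac1p+\frac1\tau\Big)\,dp.
\end{equation}
The closest antecedent is the work of Jung, Yang and Zumbrun \cite{JYZ}, who
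obtain stability in Majda's model from a weighted energy estimate under a bound
on the logarithmic derivative of $\varphi$. The full equations have in addition
a reflected acoustic wave and an entropy wave, and their coupling to the wave
that reaches the shock is not small. We control it with two indefinite Hermitian
forms, to whose derivatives the spectral parameter contributes only nonnegative
terms.

\subsubsection{Results}
\begin{thm}\label{main}
There is an absolute constant $K_0>0$ with the following property. Let
$1<\gamma\le2$. Every strong ZND detonation with $K\le K_0$ is stable, whatever
its heat release and overdrive. If its viscous Neumann shock is also stable,
then for all sufficiently small $\eps$ the viscous detonation $\bar W^\eps$ is
spectrally and nonlinearly orbitally stable.

The condition $K\le K_0$ holds if $\varphi$ is constant on the reaction zone.
More generally, it holds if $\Theta\le\E/T$ there and $\E\le K_0T_*/6$.
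\end{thm}

The ignition functions of \cite{LZ} equal $1$ above some temperature, so $K=0$
once the reaction zone is hotter than that. For such waves Theorem~\ref{main}
improves ``an even number of unstable eigenvalues'' to ``none,'' and it removes
the smallness of $q$ in the ZND limit. For $\gamma\le2$ it proves the stability
at zero activation energy that is reported numerically in \cite{Z3}. It also
contains the two limits of \cite{Z2} for such $\gamma$, since $K\to0$ in each.
For fast waves the hypotheses on $K$ and on the shock can both be verified.

\begin{cor}\label{fast}
Let $1<\gamma\le2$ and assume \eqref{transport}. Fix the unburned state and an
ignition function for which $T\Theta(T)$ is bounded as $T\to\infty$, for example
one as in \cite{LZ} or one of Arrhenius type. Then there is $\sigma_0$ such that
every strong detonation of speed $\sigma\ge\sigma_0$, for any $q$, is spectrally
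and nonlinearly orbitally stable for all sufficiently small $\eps$. In
particular there is $q_0$ such that this holds for every strong detonation with
$q\ge q_0$.
\end{cor}

Our last result shows that the hypothesis on $K$ cannot be dropped.

\begin{thm}\label{unstable}
Let $\gamma>1$, fix the speed and end states of a strong detonation with
$T_->T_*$, and take Arrhenius kinetics.
\begin{enumerate}
\item[(i)] For all sufficiently large $\E$, the determinant $D$ has at least two
positive real zeros.
\item[(ii)] If $\gamma\le2$, there is $\E_c\in[K_0T_*/6,\infty)$ such that $D$
has no zero in $\re\lam>0$ for $\E\le\E_c$. Moreover, there are
$\E_n\downarrow\E_c$ and corresponding zeros $\lam_n$, with $\re\lam_n>0$, that
converge to a point $i\omega\ne0$ of the imaginary axis.
\end{enumerate}
For each fixed $\E$ as in (i), and for $\E=\E_n$ with $n$ large, $\bar W^\eps$
has an unstable eigenvalue for all sufficiently small $\eps$. In the second case
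this eigenvalue is not real.
\end{thm}

The condition $T_->T_*$ means $p_-+p_*>\gamma+1$. For $\gamma<2$ it holds for
every $q$ if the Neumann shock is strong enough. Part (i) gives a rigorous form
to the slow nonoscillatory instability found formally by Buckmaster and Ludford
\cite{BL}. It was observed in \cite{LZ} that a loss of stability, should there
be one, has to be of galloping type. Part (ii) shows that there is one.

\subsubsection{Extensions}
The restriction $\gamma\le2$ comes from our estimates; it includes the range
$\gamma\le5/3$ given by kinetic theory. The constant $K_0$ produced by the proof
is far below the numerically observed threshold. We have not verified at $\E_c$
the nondegeneracy conditions needed for the Hopf bifurcation theorem of
\cite{TZ}. Finally, the admissible size of $\eps$ depends on the wave, and we
prove nothing for dissipation of order one. In particular Theorem~\ref{unstable}
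does not conflict with the restabilization seen in \cite{BHLZ} when $\E$ is
increased at fixed viscosity.

\section{The Lopatinski Determinant}\label{lop}
In this section $\gamma>1$ is arbitrary and $\re\lam\ge0$.

\subsection{The Linearized Equations}
Given a solution $\ell$ of \eqref{adjoint}, set $\tilde\ell=e^{-\lam\xi}\ell$
and
$$w=p\tilde\ell_3-\tilde\ell_1,\qquad v=\tilde\ell_2+u\tilde\ell_3,\qquad
\zeta=\tilde\ell_3,\qquad\psi=\tilde\ell_4/q.$$
We also write
$$y=w+v,\qquad\eta=\zeta-\beta w/p,\qquad\theta=\zeta-\psi,\qquad
\Lambda=\lam/h.$$

\begin{lemma}\label{reduce}
Equation \eqref{adjoint} is equivalent to the following system on $(p_-,p_*]$:
\begin{align}
w'&=\frac{\Lambda y}{1-M^2}+\zeta-\Theta\theta,\qquad v'=w'-\Lambda w,
\label{wv}\\
\eta'&=-\frac\beta p\eta+\frac{\beta(1-\beta)}{p^2}w
+\frac{1-M^2}{\tau}\Theta\theta,\label{eta}\\
(z\psi)'&=z'\zeta.\label{psi}
\end{align}
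Every solution satisfies $(qr\theta)'=\lam y$.
\end{lemma}

\begin{proof}
Equation \eqref{adjoint} says that for every variation $\delta W$ of the state,
$$\tilde\ell'\cdot\delta W-(\tilde\ell'-\Lambda\tilde\ell)\cdot\delta f
-h^{-1}\tilde\ell\cdot\delta R=0.$$
Take $\delta\tau,\delta u,\delta p,\delta z$ as the independent variations, so
that $\delta E=(p\,\delta\tau+\tau\,\delta p)/(\gamma-1)+u\,\delta u$. Using
$u'=1$ and \eqref{coeff}, the three terms are
\begin{align*}
\tilde\ell'\cdot\delta W&=\Big(\frac p\beta\zeta'-w'+\zeta\Big)\delta\tau
+\frac{pM^2}{\beta}\zeta'\,\delta p+(v'-\zeta)\,\delta u+q\psi'\,\delta z,\\
(\tilde\ell'-\Lambda\tilde\ell)\cdot\delta f
&=(w'-\zeta-\Lambda w)\,\delta u+(v'-\zeta-\Lambda v)\,\delta p,\\
h^{-1}\tilde\ell\cdot\delta R&=\frac{p(1-M^2)}{\beta}\,\Theta\theta
\Big(\frac{\delta\tau}\tau+\frac{\delta p}p\Big)+q\frac{z'}z\theta\,\delta z.
\end{align*}
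The coefficients of $\delta u$ and $\delta z$ give $v'=w'-\Lambda w$ and
\eqref{psi}. The coefficient of $\delta\tau$ gives
\begin{equation}\label{zeta}
\zeta'=\frac\beta p(w'-\zeta)+\frac{1-M^2}{\tau}\Theta\theta,
\end{equation}
which is \eqref{eta}. Substituting these relations in the coefficient of
$\delta p$, and using $pM^2/\tau=1-\beta$, we get the equation for $w'$.

Next, \eqref{wv} and \eqref{zeta} give
$$\zeta'=\frac{\beta\Lambda y}{bs}+\Big(\frac1\tau-\frac1p\Big)\Theta\theta.$$
Also $(z\theta)'=z\zeta'$ and $(\log\varphi(T))'=\Theta(1/p-1/\tau)$. Hence
$(qr\theta)'=qr\beta\Lambda y/(bs)=\lam y$.
\end{proof}

\subsection{The Decaying Solution}
The terms containing $\Lambda$ are diagonal in the variables
$$X=(w+v/M,\ w-v/M,\ \eta).$$
Indeed \eqref{wv}--\eqref{eta} take the form
\begin{equation}\label{X}
X'=\Lambda\diag(\mu_1,\mu_2,\mu_3)X+BX+\Theta\theta\,\mathbf n,\qquad
\mu_{1,2}=\frac1{1\mp M},\quad\mu_3=0.
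\end{equation}
The matrix $B$ and the vector $\mathbf n$ are real, smooth on $[p_-,p_*]$, and
independent of $\lam$ and $\varphi$. In the coordinates $(w,v,\eta)$, the vector
$\mathbf n$ is $(-1,-1,(1-M^2)/\tau)$. We solve \eqref{psi} by
\begin{equation}\label{avg}
\psi(p)=\frac1{z(p)}\int_{p_-}^pz'\zeta\,d\tilde p,
\end{equation}
so that $\psi(p)$ is an average of $\zeta$ over $(p_-,p)$. Put
$$\Phi(p)=-\int_p^{p_*}\Lambda\mu_1,\qquad
S(p,\tilde p)=\diag\Big(\exp\int_{\tilde p}^p\Lambda(\mu_j-\mu_1)\Big)_{j=1,2,3}.$$
The function $\re\Phi$ is nondecreasing and nonpositive, and the entries of $S$
have modulus at most $1$ for $\tilde p\le p$. We look for $X=e^\Phi V$ with
\begin{equation}\label{volterra}
V(p)=e_1+\int_{p_-}^pS(p,\tilde p)
\big(BV+\Theta e^{-\Phi}\theta\,\mathbf n\big)(\tilde p)\,d\tilde p,
\qquad e_1=(1,0,0).
\end{equation}

By \eqref{avg}, $|e^{-\Phi}\theta|(p)\le C\sup_{(p_-,p]}|V|$ with $C$
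independent of $\lam$. The $j$th term of the Picard series for \eqref{volterra}
is therefore at most $C^j(p-p_-)^j/j!$. So there is a unique bounded solution,
and $V\to e_1$ as $p\to p_-$. By dominated convergence in each term, $V(p)$ is
continuous on $\re\lam\ge0$, analytic on $\re\lam>0$, and real for real $\lam$.
For Arrhenius kinetics it is jointly continuous in $(\lam,\E)$. From now on
$(w,v,\zeta,\psi)$ denotes this solution, and
$$\chi(p)=\int_{p_-}^py\,d\tilde p.$$
Since $\theta$ is bounded and $r\to0$ as $p\to p_-$, Lemma~\ref{reduce} gives
\begin{equation}\label{theta}
qr\theta=\lam\chi,\qquad\text{that is,}\qquad
\theta=\frac{\beta\Lambda\chi}{bs}.
\end{equation}

\begin{prop}\label{formula}
On $\re\lam\ge0$ the determinant $D(\lam)$ is a continuous nonvanishing multiple
of $\lam\Delta(\lam)$, where
\begin{equation}\label{Delta}
\Delta(\lam)=\big(u_*(y-u_*\zeta)-\chi\big)\big|_{p=p_*}.
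\end{equation}
In particular, the ZND detonation is stable if and only if $\Delta$ has no zero
in $\re\lam\ge0$.
\end{prop}

\begin{proof}
The solution $\ell$ that we have constructed is nontrivial, and it is a bounded
vector times $\exp(-\lam\int_0^\xi(\mu_1-1)\,d\xi)$. Since $\mu_1>1$, it spans
the decaying space for $\re\lam>0$. By continuity it spans the extension of that
space to $\re\lam=0$. Now $W_*-W_+=u_*(-1,1,p_*,0)$, so
$\ell(0)\cdot(W_*-W_+)=u_*(y-u_*\zeta)$. Finally
$\ell(0)\cdot R(W_*)=qr\theta=\lam\chi$.
\end{proof}

\subsection{Calculation of $D'(0)$}
The next proposition recovers the low-frequency condition of \cite{LZ,JLW}.

\begin{prop}\label{low}
At $\lam=0$ the solution does not depend on $\varphi$, we have $\chi(p_*)>0$,
and
$$\Delta(0)=\frac{u_-}2\Big(1+M_--\frac{\beta u_-}{p_-}\Big)>0.$$
\end{prop}

\begin{proof}
At $\lam=0$ we have $\theta=0$ by \eqref{theta}. Thus $w'=v'=\zeta$, and
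$\zeta'=0$ by \eqref{zeta}. The values at $p_-$ are $w=1/2$, $v=M_-/2$ and
$\zeta=\beta/(2p_-)$, so $y>0$ throughout. The function $uy-u^2\zeta-\chi$ has
derivative zero, and we evaluate it at $p_-$. The sign follows from
$0<u_-<p_-$.
\end{proof}

\subsection{Large $\lam$ Behavior}
Nonvanishing at high frequency was proved in \cite{Z2}. We include a short
argument because we need the sign and the uniformity.

\begin{prop}\label{high}
As $|\lam|\to\infty$ in $\re\lam\ge0$, $\Delta(\lam)$ tends to a positive limit.
For Arrhenius kinetics, the zeros of $\Delta$ in $\re\lam\ge0$ remain bounded
when $\E$ does.
\end{prop}

\begin{proof}
If $a$ is smooth and positive on $[p_-,p_*]$ and $g$ is integrable, then
$$\int_{p_-}^p\exp\Big(-\lam\int_{\tilde p}^p\frac ah\Big)g(\tilde p)\,d\tilde p
\longrightarrow0.$$
This follows by integration by parts for $g\in C_c^1(p_-,p)$, and by
approximation in $L^1$ in general. The second and third entries of $S$ are
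kernels of this form. So is the factor $e^{\Phi(\tilde p)-\Phi(p)}$ that appears
in $e^{-\Phi}\psi$.

By induction and dominated convergence, each term of the Picard series tends
pointwise to a multiple of $e_1$. Hence $V\to V^\infty e_1$, where
$$(V^\infty)'=\big(B_{11}+\beta\Theta\mathbf n_1/(2p)\big)V^\infty,\qquad
V^\infty(p_-)=1.$$
Thus $V^\infty>0$. Since $\chi(p_*)\to0$ by \eqref{theta}, we obtain
$$\Delta(\lam)\longrightarrow
\frac{u_*}2\Big(1+M_*-\frac{\beta u_*}{p_*}\Big)V^\infty(p_*)>0.$$
The same argument applies along any sequence $(\lam_n,\E_n)$ with
$|\lam_n|\to\infty$ and $\E_n$ convergent.
\end{proof}

\section{Stability for Arbitrary $q$}\label{stabsec}
In this section $1<\gamma\le2$, so $0<\beta\le1/2$, and $\re\lam\ge0$. The
constants $C$, and those implicit in $O(\cdot)$, are absolute. They do not
depend on $\gamma$, $p_-$, $p_*$, $k$, $\varphi$ or $\lam$.

\subsection{Two Hermitian Forms}
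Define
$$F=\re(\bar wv),\qquad H=|v|^2+M^2|w|^2,\qquad
G=2F-H=(1-M^2)|w|^2-|w-v|^2.$$
As $p\to p_-$ we have $X_2/X_1\to0$. Hence $F/|X_1|^2\to M_-/4$ and
$G/|X_1|^2\to M_-(1-M_-)/2$, so both $F$ and $G$ are positive near $p_-$.

\begin{lemma}\label{forms}
Wherever $F\ge0$,
\begin{align}
F'&\ge\frac\beta p\big(|w|^2+F\big)-|\eta||y|-\Theta|\theta||y|,\label{F}\\
\frac{G'}b&\ge\frac{|w|^2}{p^2}-\frac{p|\eta|^2}{4\beta}-\Theta|\theta||w|.
\label{G}
\end{align}
\end{lemma}

\begin{proof}
Let $g=\zeta-\Theta\theta=\beta w/p+\eta-\Theta\theta$. From \eqref{wv} and
$(1-M^2)'=b/p^2$ we compute
\begin{align*}
F'&=\Big(\frac{|y|^2}{1-M^2}-|w|^2\Big)\re\Lambda+\re(g\bar y),\\
G'&=4F\re\Lambda+\frac b{p^2}|w|^2+\frac{2bs}p\re(g\bar w).
\end{align*}
If $F\ge0$ then $|y|\ge|w|$, so both terms containing $\Lambda$ are nonnegative.
Inequality \eqref{F} follows from $\re(w\bar y)=|w|^2+F$. Inequality \eqref{G}
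follows from $2s\le p$ and $\beta|w|^2/p-|\eta||w|\ge-p|\eta|^2/(4\beta)$.
\end{proof}

\subsection{The Main Estimate}
\begin{prop}\label{estimate}
If $K$ is smaller than an absolute constant, then $F>0$ on $(p_-,p_*]$, and at
$p=p_*$
\begin{align}
u_*|\eta|&\le\Big(\frac37\sqrt{1-\beta}+CK\Big)\sqrt F,\label{etabound}\\
\frac{|\chi|}{u_*}&\le\Big(\frac32\sqrt{1-\beta}+CK\Big)\sqrt F.
\label{chibound}
\end{align}
\end{prop}

\begin{proof}
Let $p_1\in(p_-,p_*]$ be any point such that $F\ge0$ on $(p_-,p_1]$. Until the
end of Step~3, all suprema and estimates refer to this interval. Put
$$I(p)=\int_{p_-}^p\frac{|w|^2}{\tilde p^{\,2}}\,d\tilde p,\qquad
N^2=I(p_1)+\sup H.$$
Then $0<N<\infty$. We assume $K\le1/4$. Since $pM^2=1-(1-\beta)s\ge\beta$, we
have
\begin{equation}\label{elem}
M^2\ge\frac\beta2,\qquad\frac{\beta|w|}p\le\sqrt\beta\,N,\qquad
|w|+|y|\le\frac{3N}M.
\end{equation}
By \eqref{K} and $M^{-2}=\gamma p/\tau$, we also have $\int\Theta/\tau\le K$ and
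$\int\Theta/M^2\le4K$.

\smallskip
\emph{Step 1: the entropy component.} Integrate \eqref{eta} from $p_-$, where
$\eta$ vanishes, with the integrating factor $p^\beta$. The Cauchy--Schwarz
inequality and $\int_1^p\tilde p^{\,-2}d\tilde p=s/p$ give
$$|\eta(p)|\le\beta(1-\beta)\sqrt{sI(p)/p}+K\sup|\theta|.$$
By \eqref{avg} and \eqref{elem},
$\sup|\theta|\le2\sup|\zeta|\le2\sqrt\beta N+2\sup|\eta|$. Together these give
$\sup|\eta|\le3\sqrt\beta N$ and $\sup|\theta|\le8\sqrt\beta N$. Hence
\begin{equation}\label{etapt}
|\eta(p)|\le\beta(1-\beta)\sqrt{sI(p)/p}+8K\sqrt\beta\,N.
\end{equation}
We square this and use $\beta(1-\beta)^2\le4/27$, $\int s\,dp\le1/2$ and the
monotonicity of $I$. This gives the first of the bounds
\begin{equation}\label{errors}
\begin{aligned}
\int_{p_-}^p\frac{\tilde p\,|\eta|^2}\beta\,d\tilde p
&\le\frac2{27}I(p)+CKN^2,\\
\int_{p_-}^{p_1}\Theta|\theta|\big(|w|+|y|\big)\,dp&\le CKN^2.
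\end{aligned}
\end{equation}
The second follows from \eqref{elem} and the bound on $\theta$.

\smallskip
\emph{Step 2: the form $G$.} Since $G>0$ near $p_-$, integration of \eqref{G}
yields
\begin{equation}\label{Glow}
\frac{G(p)}b\ge\frac{53}{54}I(p)-CKN^2.
\end{equation}
On the other hand $H\ge2MF$. With $M_0=\sqrt{\beta/2}$ we have
$\beta\le M_0\le M$ and $b=2(1-M_0^2)$, so
$$\frac Gb\le\frac{2(1-M_0)}bF=\frac F{1+M_0}\le\frac F{1+\beta}.$$
Therefore
\begin{equation}\label{I}
I(p)\le\frac{54}{53}\,\frac{F(p)}{1+\beta}+CKN^2.
\end{equation}
From \eqref{Glow} and $|y|^2=4F+|w-v|^2=4F+(1-M^2)|w|^2-G$ we also get
\begin{equation}\label{y}
H\le2F+CKN^2,\qquad|y|^2\le4F+\frac{bs}p|w|^2+CKN^2.
\end{equation}

\smallskip
\emph{Step 3: the form $F$.} As $bs/p<1$, \eqref{y} implies
$F\ge(|y|^2-|w|^2)/4-CKN^2$. Insert this in \eqref{F}, and use
$\beta|y|^2/(4p)-|\eta||y|\ge-p|\eta|^2/\beta$. We find
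\begin{equation}\label{Flow}
F'\ge\frac{3\beta}{4p}|w|^2-\rho,\qquad
\rho:=\frac{p|\eta|^2}\beta+\Theta|\theta||y|+CKN^2.
\end{equation}
By \eqref{errors},
\begin{equation}\label{rho}
\int_{p_-}^{p_1}\rho\,dp\le\frac2{27}I(p_1)+CKN^2.
\end{equation}
Thus $\sup F\le F(p_1)+\frac2{27}I(p_1)+CKN^2$. Combining this with \eqref{I}
and \eqref{y} gives $N^2\le CF(p_1)+CKN^2$. If $K$ is below an absolute
constant, it follows that
$$0<N^2\le CF(p_1).$$
So $F$ cannot have a first zero in $(p_-,p_*]$, and it is positive on that whole
interval. We may now take $p_1=p_*$. We write $F_*$ and $I_*$ for the values
there, and we replace each error $CKN^2$ by $CKF_*$.

\smallskip
\emph{Step 4: the bound on $\eta$.} We have $u_*\le2$ and $s/p\le1/2$. The
function $\beta^2(1-\beta)/(1+\beta)$ increases on $[0,1/2]$ to the value
$1/12$. Hence \eqref{etapt} and \eqref{I} give
\begin{align*}
u_*^2|\eta(p_*)|^2&\le2\beta^2(1-\beta)^2I_*+CKF_*\\
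&\le\Big(\frac{108}{53}\,\frac{\beta^2(1-\beta)^2}{1+\beta}+CK\Big)F_*
\le\Big(\frac9{53}(1-\beta)+CK\Big)F_*.
\end{align*}
Since $9/53<(3/7)^2$ and $1-\beta\ge1/2$, this proves \eqref{etabound}.

\smallskip
\emph{Step 5: the bound on $\chi$.} Integrate $F=(sF)'-sF'$ over $(p_-,p_*)$.
The boundary term at $p_-$ has a favorable sign, so \eqref{Flow} gives
$$4\int F\le4s_*F_*-3\beta\int\frac sp|w|^2+4s_*\int\rho.$$
We insert this in the integral of \eqref{y}. Note that $b-3\beta=2-4\beta\ge0$,
that $\int s|w|^2/p\le2s_*I_*$, and that $p_*-p_-\le s_*$. With \eqref{rho} we
obtain
$$\int_{p_-}^{p_*}|y|^2\,dp\le
4s_*\Big(F_*+\Big(1-2\beta+\frac2{27}\Big)I_*+CKF_*\Big).$$
Now $|\chi(p_*)|^2\le s_*\int|y|^2$ and $u_*=2s_*$. So by \eqref{I},
$$\frac{|\chi(p_*)|^2}{u_*^2}\le
\Big(\frac{111-55\beta}{53(1+\beta)}+CK\Big)F_*.$$
The fraction on the right is at most $\frac94(1-\beta)$ exactly when
$477\beta^2-220\beta-33\le0$. This convex quadratic is negative at $\beta=0$ and
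at $\beta=1/2$, hence in between. This proves \eqref{chibound}.
\end{proof}

\subsection{Nonvanishing of $\Delta$}
\begin{proof}[Proof of Theorem~\ref{main}]
Let $\alpha=1-\beta u_*/p_*$, so that $\alpha\ge1-\beta$ by \eqref{profile}. At
$p=p_*$,
$$\frac{\Delta(\lam)}{u_*}=(\alpha w+v)-u_*\eta-\frac\chi{u_*},\qquad
|\alpha w+v|^2=|\alpha w-v|^2+4\alpha F\ge4(1-\beta)F.$$
By Proposition~\ref{estimate},
$$\frac{|\Delta(\lam)|}{u_*}\ge
\Big(\Big(2-\frac37-\frac32\Big)\sqrt{1-\beta}-CK\Big)\sqrt{F_*}
\ge\Big(\frac1{14\sqrt2}-CK\Big)\sqrt{F_*}.$$
For $K\le K_0$, with $K_0$ a suitable absolute constant, this is positive for
every $\lam$ with $\re\lam\ge0$. By Proposition~\ref{formula} the ZND detonation
is stable. The viscous statements follow from Theorem~\ref{limit}(i) and (iii).

Finally, suppose that $\Theta\le\E/T$ on the reaction zone. Since $1<p<2$ and
$T=p\tau$,
\begin{equation}\label{Kbound}
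K\le\E\int_{p_-}^{p_*}\frac{\gamma+1}{p^2\tau^2}\,dp
\le\frac{(\gamma+1)\E}{\tau_*}\le\frac{6\E}{T_*}.
\end{equation}
This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{fast}]
In the reaction zone $\tau\ge\tau_*$ and $p>p_*/2$, so $T>T_*/2$. Return to the
original units, with the unburned state fixed. As $\sigma\to\infty$, the
Mach number of the Neumann shock and $T_*$ both tend to infinity, and neither
depends on $q$. So for large $\sigma$ the bound $\Theta\le\E/T$ holds on the
reaction zone with a fixed $\E$, and $K\le K_0$ by \eqref{Kbound}. The viscous
Neumann shock is stable by Theorem~\ref{shock}, and Theorem~\ref{main} applies.

For the last statement, \eqref{profile} gives $q\le bp_s^2/(2\beta\sigma^2)$ in
the original units. The inflow is supersonic, so $p_+<\sigma^2\tau_+$. Hence
$q\le2\sigma^2\tau_+^2/(\gamma^2-1)$, and large $q$ forces large $\sigma$.
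\end{proof}

\section{Large Activation Energy}\label{instabsec}
We now fix $\gamma>1$ and $(p_-,p_*)$ with $T_->T_*$, and we take Arrhenius
kinetics. Constants may depend on these fixed quantities but not on $\E$. We have
$$T(p)-T_*=(p_*-p)(p+p_*-\gamma-1).$$
Hence there is $\delta>0$ such that
\begin{equation}\label{gap}
\frac1{T_*}-\frac1{T(p)}\ge\delta(p_*-p)\quad\text{on }[p_-,p_*],
\qquad m:=\frac{T_*}{p_*-\tau_*}>0.
\end{equation}
For large $\E$ the gas therefore spends almost all of its reaction time near the
Neumann state. We look at frequencies comparable to $h_*=h(p_*)$.

\subsection{The Limiting Determinant}
\begin{prop}\label{asym}
There is $\Delta_1>0$ such that for each fixed real $L\ge0$,
$$\lim_{\E\to\infty}\Delta(Lh_*)=\Delta(0)-L\Delta_1.$$
\end{prop}

\begin{proof}
With $\lam=Lh_*$, \eqref{coeff} and \eqref{gap} give
$$0\le\Lambda=L\,\frac{(s_*^2-s_-^2)s}{(s^2-s_-^2)s_*}\,
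e^{-\E(1/T_*-1/T)}\le\frac{Ce^{-\delta\E(p_*-p)}}{p-p_-}.$$
So $\Phi\to0$ and $S\to\mathrm{Id}$, locally uniformly away from $p_-$. Since
$\Phi$ is nondecreasing, $|e^{-\Phi}\chi|(p)\le C(p-p_-)\sup_{(p_-,p]}|V|$. By
\eqref{theta}, it follows that
\begin{equation}\label{spike}
|\Theta e^{-\Phi}\theta|(p)\le C\E e^{-\delta\E(p_*-p)}\sup_{(p_-,p]}|V|.
\end{equation}
The coefficient on the right has bounded integral. Gronwall's inequality in
\eqref{volterra} then shows that $V$ is bounded independently of $\E$.

Let a superscript $0$ denote the solution at $\lam=0$. It satisfies
$V^0=e_1+\int_{p_-}^pBV^0$. Subtracting this from \eqref{volterra}, we get
\begin{equation}\label{diff}
V-V^0=\int_{p_-}^pB(V-V^0)+\int_{p_-}^p(S-\mathrm{Id})BV
+\int_{p_-}^pS\,\Theta e^{-\Phi}\theta\,\mathbf n.
\end{equation}
The last two terms are uniformly bounded. The first of them tends to zero for
every $p$, by dominated convergence. The second tends to zero for every $p<p_*$,
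by \eqref{spike}. Gronwall's inequality gives $V\to V^0$ pointwise on
$(p_-,p_*)$. By dominated convergence again, $\chi\to\chi^0$ uniformly.

It remains to evaluate the last term of \eqref{diff} at $p=p_*$. By
\eqref{spike}, only an arbitrarily small neighborhood of $p_*$ contributes.
There $\Theta\theta=\beta\Theta\Lambda\chi/(bs)$, with $\Theta=\E/T$ and
$$\frac1{T_*}-\frac1T=\frac{p_*-p}{mT_*}+O\big((p_*-p)^2\big).$$
So $\Theta\Lambda$ is an approximate identity at $p_*$, of limiting mass $Lm$.
Hence
$$V(p_*)\longrightarrow V^0(p_*)+J\,\mathbf n(p_*),\qquad
J=\frac{Lm\beta\chi^0(p_*)}{bs_*}.$$
Adding $J\mathbf n(p_*)$ lowers both $w$ and $v$ by $J$. It raises $\zeta$ by
$$J\Big(\frac{1-M_*^2}{\tau_*}-\frac\beta{p_*}\Big)
=J\Big(\frac1{\tau_*}-\frac1{p_*}\Big)=\frac Jm.$$
By \eqref{Delta}, $\Delta(Lh_*)\to\Delta(0)-u_*(2+u_*/m)J$. This is the
assertion, with
$$\Delta_1=\frac{2\beta}b(2m+u_*)\chi^0(p_*),$$
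which is positive by Proposition~\ref{low}.
\end{proof}

\subsection{Real and Galloping Instabilities}
\begin{proof}[Proof of Theorem~\ref{unstable}]
(i) The function $\Delta$ is real and continuous on $[0,\infty)$. It is positive
at $0$ and near $+\infty$, by Propositions~\ref{low} and \ref{high}. Fix
$L>\Delta(0)/\Delta_1$. By Proposition~\ref{asym}, $\Delta(Lh_*)<0$ for all
large $\E$. So $\Delta$ has a zero in $(0,Lh_*)$ and another in $(Lh_*,\infty)$.

(ii) Let $\E_c$ be the infimum of those $\E\ge0$ for which $\Delta$ has a zero
in $\re\lam>0$. It is finite by (i), and it is at least $K_0T_*/6$ by
Theorem~\ref{main}. By Hurwitz's theorem a zero in the open half plane persists
under small changes of $\E$, so there is none at $\E=\E_c$. Hence there are
$\E_n\downarrow\E_c$ and zeros $\lam_n$ with $\re\lam_n>0$.

By Proposition~\ref{high} a subsequence of the $\lam_n$ converges. Its limit is
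a zero of $\Delta$ for $\E=\E_c$, so it lies on the imaginary axis. It is not
$0$, by Proposition~\ref{low}. In particular $\lam_n$ is not real for large $n$.

The statements about $\bar W^\eps$ follow from Theorem~\ref{limit}(ii).
\end{proof}

\end{document}
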